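\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

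\begin{document}

\title[Mating all anti-polynomials with the anti-Hecke group]{Mating all anti-polynomials with connected Julia set with the anti-Hecke group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every antiholomorphic polynomial of degree $d\geq2$ with connected Julia set can be mated with the anti-Hecke group as a $d$:$d$ algebraic correspondence. This establishes the antiholomorphic Bullett--Freiberger conjecture in its polynomial form, with no condition on critical orbits, renormalization or local connectivity. We also prove the holomorphic conjecture for all polynomials without an irrationally indifferent fixed point. The main tool is a surgery that turns the basin of infinity into a parabolic basin and allows critical orbits to accumulate at the point of surgery.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

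\section{Introduction}

Rational maps and Kleinian groups are both special cases of algebraic correspondences. Bullett and Penrose \cite{BP} found that one correspondence can contain a map and a group at the same time: it may act as the modular group on one part of the sphere and as a quadratic polynomial on the rest. This paper concerns the question of which polynomials occur in such combinations.

\subsection*{Matings and the Bullett--Freiberger conjecture}

Fix $d\geq2$ and a regular ideal $(d+1)$-gon centered at $0\in\D$. The \emph{anti-Hecke group} $\pmb{\Gamma}_d$ is generated by the rotation of order $d+1$ about $0$ and the reflection in one side of the polygon. Replacing the reflection by the half-turn about the midpoint of that side gives the \emph{Hecke group} $\mathcal H_{d+1}$.

Let $p$ be an (anti-)polynomial of degree $d$ with connected filled Julia set $\cK(p)$. A $d$:$d$ correspondence on $\Ch$ is a \emph{mating} of $p$ and one of these groups if the sphere splits into two completely invariant sets, a simply connected domain $\mathcal T$ and a compact set $\cK_-\cup\cK_+$, as follows.
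\begin{itemize}
\item A conformal map $\D\to\mathcal T$ carries the orbits of the group to the grand orbits of the correspondence.
\item A homeomorphism of $\Ch$, conformal on $\Int\cK(p)$, conjugates $p\vert_{\cK(p)}$ to a $d$-to-$1$ branch of the correspondence on $\cK_-$. An involution interchanging $\cK_-$ and $\cK_+$ conjugates this branch to a backward branch.
\end{itemize}
It is a \emph{David mating} if the homeomorphism can be chosen to be a David map whose $\overline\partial$-derivative vanishes almost everywhere on $\cK(p)$. Here a David map is an orientation-preserving $W^{1,1}_{\rm loc}$ homeomorphism whose dilatation exceeds $n$ only on a set of spherical area $O(e^{-an})$, for some $a>0$.

Bullett and Freiberger \cite[\S3]{BF} conjectured that every polynomial with connected Julia set can be mated with the Hecke group. The antiholomorphic form of this problem was taken up by Lyubich, Mazor and Mukherjee \cite{LMM}.

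\subsection*{Parabolic maps and earlier work}

The groups above have a cusp, whereas a polynomial is expanding outside its filled Julia set. This mismatch disappears for parabolic maps. Put
$$
b_d(z)=\frac{(d+1)z^d+(d-1)}{(d-1)z^d+(d+1)},\qquad B_d(z)=b_d(\overline z).
$$
Let $\cF_d$ be the class of degree $d$ anti-rational maps $R$ with a parabolic fixed point at $\infty$ and a marked, completely invariant immediate basin of $\infty$ on which $R$ is conformally conjugate to $B_d\vert_\D$. The complement of this basin is denoted by $\cK(R)$. Let $\cF_d^+$ be the analogous class of rational maps, defined by $b_d$. The main theorem of \cite{LMM} mates every member of $\cF_d$ with $\pmb\Gamma_d$. The holomorphic counterpart is due to Bullett, Lomonaco, Lyubich and Mukherjee \cite{BLLM}, and for $d=2$ to Bullett and Lomonaco \cite{BL}.

Less was known for polynomials. Ha\"issinsky's surgery \cite{Hai} creates a parabolic point at a repelling fixed point provided that the critical orbits stay away from it. Collet--Eckmann quadratic polynomials were mated with the modular group in \cite{BH}, and semi-hyperbolic anti-polynomials with $\pmb\Gamma_d$ in \cite[Theorem~C]{LMM}. Petersen and Roesch \cite{PR}, using \cite{Hai} and \cite{DL} for indifferent fixed points, conjugate every quadratic polynomial with connected Julia set to a member of $\cF_2^+$. This settles the holomorphic case $d=2$. In arbitrary degree, the strongest result we know of is due to Luo, Lyubich and Mukherjee \cite[Theorems~1.5 and~1.9]{LLM}. It covers (anti-)polynomials that are geometrically finite, or are finitely renormalizable with all cycles repelling. Thus it leaves out, in general, infinitely renormalizable maps, maps with Siegel or Cremer cycles, and maps that have both a non-repelling cycle and a recurrent critical point in the Julia set.

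\subsection*{Main results}

In the antiholomorphic setting we remove all of these restrictions.

\begin{thmx}\label{thmA}
Let $p$ be an anti-polynomial of degree $d\geq2$ with connected Julia set. Then there is a polynomial $f$ of degree $d+1$, univalent on $\overline\D$ and with a unique critical point on $\mathbb S^1$, such that the correspondence
\begin{equation}\label{corr}
\frac{f(w)-f(1/\overline z)}{w-1/\overline z}=0
\end{equation}
is a mating of $p$ and $\pmb\Gamma_d$. If $p$ has no parabolic fixed point, it is a David mating.
\end{thmx}

\begin{thmx}\label{thmB}
Let $p$ be a polynomial of degree $d\geq2$ with connected Julia set. Suppose that $p$ has no irrationally indifferent fixed point, or that its Julia set is locally connected, or that $d=2$. Then there is a holomorphic correspondence that is a mating of $p$ and $\mathcal H_{d+1}$. If $p$ has no fixed point of multiplier $1$, it is a David mating.
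\end{thmx}

Cycles of higher period are unrestricted in Theorem~\ref{thmB}. For $d=2$, only the David regularity is new. We do not prove the holomorphic conjecture in full: the case where $d\geq3$, there is an irrationally indifferent fixed point, and the Julia set is not locally connected is not covered. The multicritical bounds of \cite{DLZ}, which we do not use, may be relevant there.

Both theorems come from the following surgery. Let $\beta$ be the landing point of a fixed external ray. Roughly, $\beta$ is \emph{tame} if the pullbacks of small disks around its other preimages are small whenever they come close to $\beta$ (Definition~\ref{tame_def}).

\begin{thmx}\label{thmC}
Let $p$ be an anti-polynomial (respectively, a polynomial) of degree $d\geq 2$ with connected Julia set, and let a fixed ray of $p$ land at a tame point $\beta$. Then there are $R\in\cF_d$ (respectively, $R\in\cF_d^+$) and an orientation-preserving homeomorphism $h$ of $\Ch$, conformal on $\Int\cK(p)$, such that $h(\cK(p))=\cK(R)$, $h(\beta)=\infty$, and $h\circ p=R\circ h$ on $\cK(p)$ and on a neighborhood of $\cK(p)\setminus\{\beta\}$. If $\beta$ is repelling, then $h$ is a David map and $\overline\partial h=0$ almost everywhere on $\cK(p)$.
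\end{thmx}

\subsection*{Proof ideas and organization of the paper}

In Section~\ref{tame_sec} we look for tame points. A failure of tameness produces an invariant continuum, and a fixed point theorem of \cite{BFMOT} forces this continuum to contain or surround an irrationally indifferent fixed point of $p$ or $p^2$. This step is in the spirit of the results on periodic fibers in \cite{Kiwi,BFMOT}. For anti-polynomials we then show that each non-tame point uses up two critical points. There are $d+1$ fixed rays, at most two landing at each point, and only $d-1$ critical points. Hence some landing point is tame. The count relies on the Mother Hedgehog Theorem from the preprint \cite{DL} of Dudko and Lyubich. Theorem~\ref{thmA} needs that result only when $d\geq3$ and $p$ has an irrationally indifferent cycle of period two.

In Section~\ref{nice_sec} we build nice neighborhoods of the preimages of a tame point, following Rivera-Letelier \cite{RL}. First entry maps to them have bounded degree, whatever the critical orbits do. This yields the area estimates that replace the hypothesis of \cite{Hai}.

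Section~\ref{surgery_sec} contains the surgery, which is based on a sector model as in \cite{Hai} (see Appendix~\ref{model_app}). When $\beta$ is parabolic, David's condition is not available. We therefore prove convergence of quasiconformal approximations directly, using test functions that are constant where the dilatation is large. This device is related to Schramm's transboundary extremal length \cite{Sch} and to the nested disk systems of Cui and Tan \cite{CT}. The main theorems are deduced in Section~\ref{main_sec}.

\section{Tame fixed points}\label{tame_sec}

\noindent\textbf{Notation.}
\begin{itemize}
\item $p$ is a monic polynomial or anti-polynomial of degree $d\geq2$ with connected Julia set $\cJ$, filled Julia set $\cK$, and basin of infinity $\Omega$. Its iterates are written $p^k$. We set $g=p$ in the holomorphic case and $g=p^2$ otherwise.
\item A \emph{pullback of order $k\geq0$} of an open set $V$ is a component $W$ of $p^{-k}(V)$. Its \emph{degree} is the degree of $p^k\vert_W$. Pullbacks of simply connected domains are simply connected, and those of Jordan domains are Jordan domains.
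\item $|A|$ is the area of $A$. For a compact set $F\subset\C$, $\widehat F$ is the union of $F$ and its bounded complementary components.
\end{itemize}

We will use the following \emph{shrinking principle}. On a bounded domain that meets $\Omega$, univalent branches of $p^{-k}$ have derivatives tending locally uniformly to zero as $k\to\infty$. Indeed, the branches are uniformly bounded, and each limit sends an open set into $\cJ$ and is therefore constant.

\subsection{An invariant continuum}

Let $\beta$ be the landing point of a ray fixed by $p$. It is a fixed point of $g$ that is repelling, or parabolic with multiplier $1$. Finitely many rays land at $\beta$, and all are fixed by $g$ \cite[\S18]{Mil}. Put
$$
X=p^{-1}(\beta)\setminus\{\beta\},\qquad X_r=\bigcup_{x\in X}B(x,r).
$$
The set $X$ is non-empty and consists of non-periodic points of $\cJ$.

\begin{definition}\label{tame_def}
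The point $\beta$ is \emph{tame} if there is $r_0>0$ such that the diameter of a pullback $W$ of $X_{r_0}$ tends to $0$ as $\dist(W,\beta)\to0$.
\end{definition}

Let $\cS$ be the union of $\beta$ and the rays landing at it. The components of $\C\setminus\cS$ are the \emph{sectors}. Near $\beta$, the map $p$ sends each sector $S$ into a sector $S'$, and $g$ sends $S$ into itself. We consider only radii $r$ for which $X_r$ misses the invariant set $\cS$, so each pullback of $X_r$ lies in a sector. Let $N_S(r,\delta)$ be the union of $B(\beta,\delta)$ and all pullbacks of $X_r$ in $S$ that meet $B(\beta,\delta)$. Define
$$
F_S(r)=\bigcap_{\delta>0}\overline{N_S(r,\delta)},\qquad F_S=\bigcap_{r>0}F_S(r),\qquad F=\bigcup_SF_S .
$$

A \emph{cut} is a curve made of two external rays and an arc in $\cK$ (possibly a point) joining their landing points, such that the curve misses $\beta$ and its forward orbit stays at a positive distance from $X$. A cut divides $\C$ into two sides. For example, two periodic rays landing at a common point other than $\beta$ form a cut.

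\begin{lemma}\label{F_lem}
\begin{enumerate}
\item $F_S$ is a continuum, $\beta\in F_S\subset\cJ\cap\overline S$, and $p(F_S)\subset F_{S'}$.
\item For any cut, $\widehat F$ lies in the closure of the side containing $\beta$.
\item If $F=\{\beta\}$, then $\beta$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The sets $N_S(r,\delta)$ are bounded, connected, and monotone in $r$ and $\delta$. For small $\delta$ the pullbacks involved have positive order, so $p(N_S(r,\delta))\subset N_{S'}(r,C\delta)$. Hence $p(F_S(r))\subset F_{S'}(r)$. By the classification of Fatou components, each Fatou point has a neighborhood whose orbit stays away from $X$. Such a point is not in $F_S$.

(2) For small $r$ and $\delta$, the connected set $N_S(r,\delta)$ misses the cut. The other side is connected and unbounded, so it misses $\widehat F$ as well as $F$.

(3) For small $r$, the invariant set $F(r)=\bigcup_SF_S(r)$ lies in a neighborhood of $\beta$ as small as we please. If $z\in F(r)\setminus\{\beta\}$, its orbit stays in that neighborhood. Then $\beta$ is parabolic and $z$ is in its basin. So the orbits of all points near $z$ remain close to $\beta$ and avoid $X_r$. This is impossible, since $z$ is a limit of points in pullbacks of $X_r$. Thus $F(r)=\{\beta\}$, and $\beta$ is tame.
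\end{proof}

\subsection{Background results}

The first four statements concern a holomorphic polynomial $g$ with connected Julia set.

\begin{enumerate}
\item[(P1)] \cite[Theorem~7.5.2]{BFMOT} Let $Y$ be a non-degenerate full continuum in the filled Julia set with $g(Y)\subset Y$. Then $Y$ contains an invariant parabolic basin, or a fixed point that is neither repelling nor parabolic, or a repelling or parabolic fixed point at which no fixed ray lands.
\item[(P2)] \cite{RY} Bounded immediate attracting or parabolic basins are Jordan domains.
\item[(P3)] \cite[Theorem~3.3]{GM} The closed fixed rays divide $\C$ into regions, each containing exactly one fixed point or exactly one invariant immediate parabolic basin, but not both. In particular, two such objects are separated by a pair of fixed rays with a common landing point.
\item[(P4)] \cite[Theorem~B]{BOPT} Let $Y$ be a full continuum with $g(Y)=Y$ that is a component of $g^{-1}(Y)$ and contains the immediate basins of all its attracting and parabolic periodic points. Then $Y$ is the filled Julia set of a polynomial-like restriction of $g$.
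\item[(P5)] \cite[Theorem~1.2]{DL} A quadratic polynomial with an irrationally indifferent fixed point has a compact set that contains the critical point and is mapped homeomorphically onto itself.
\end{enumerate}

\begin{lemma}\label{quad_lem}
Let $q$ be a quadratic-like map with an irrationally indifferent fixed point and a repelling fixed point $\beta$. Then the closure $P_q$ of the critical orbit does not contain $\beta$.
\end{lemma}

\begin{proof}
By straightening \cite{DH} and (P5), $q$ is injective on $P_q$. Suppose that $\beta\in P_q$. The critical orbit then enters every small linearizing disk around $\beta$. Just before its first entry, it is close to the preimage $x\neq\beta$ of $\beta$. So $x\in P_q$, contradicting injectivity.
\end{proof}

\subsection{The obstruction to tameness}

\begin{proposition}\label{neutral_prop}
If $F_S\neq\{\beta\}$, then $\widehat F_S$ contains an irrationally indifferent fixed point of $g$.
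\end{proposition}

\begin{proof}
The full continuum $\widehat F_S\subset\cK$ is mapped into itself by $g$. We rule out the other possibilities in (P1).

Suppose that $\widehat F_S$ contains an attracting fixed point or an invariant parabolic basin. Since $F_S\subset\cJ$, in both cases it contains an invariant immediate basin $U$. By (P2), $g\vert_{\overline U}$ is conjugate to a Blaschke product of degree at least two on $\overline\D$. Choose two periodic points on $\partial U$, different from $\beta$, that are repelling both for $g$ and for the Blaschke product. Join them by a hyperbolic geodesic of $U$. By linearization at the endpoints, the orbit of this geodesic accumulates on $\cJ$ only at the two cycles and possibly at the parabolic point of $U$. Adding a periodic external ray at each endpoint, we get a cut. Both of its sides meet $U$, contradicting Lemma~\ref{F_lem}(2).

Suppose next that $\widehat F_S$ contains a repelling or parabolic fixed point $y$ at which no $g$-fixed ray lands. Then $y\in F_S\setminus\{\beta\}$. The rays landing at $y$ are periodic and divide the plane into wedges, which $g$ permutes near $y$ without fixing any. By Lemma~\ref{F_lem}(2), $F_S\setminus\{y\}$ lies in a single wedge. But it has points arbitrarily close to $y$, and $g$ sends these to another wedge. This contradicts invariance.
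\end{proof}

\begin{corollary}\label{tame_cor}
The point $\beta$ is tame in each of the following cases:
\begin{enumerate}
\item $g$ has no irrationally indifferent fixed point;
\item $\cJ$ is locally connected;
\item $p$ is a holomorphic quadratic polynomial.
\end{enumerate}
\end{corollary}

\begin{proof}
Case (1) is immediate. In case (2) there are no Cremer points, and an invariant Siegel disk $\Delta$ of $g$ is a Jordan domain on whose closure $g$ is conjugate to an irrational rotation \cite[\S\S18--19]{Mil}. The union of $\overline\Delta$ and all rays landing on $\partial\Delta$ is closed, $g$-invariant, and free of preperiodic points in $\cJ$. So there is a cut crossing $\Delta$, and $\Delta\not\subset\widehat F_S$. Hence $F=\{\beta\}$.

In case (3) we may assume that there is an irrationally indifferent fixed point. Then $\beta$ is a simple fixed point, hence repelling. By Lemma~\ref{quad_lem}, all pullbacks of a small $X_{2r}$ are univalent. The order of a pullback of $X_r$ tends to infinity as it approaches $\beta$, so the shrinking principle applies.
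\end{proof}

\subsection{Counting critical points of an anti-polynomial}

In this subsection $p$ is antiholomorphic. Suppose that $\beta$ is not tame. Fix a sector $S$ with $F_S\neq\{\beta\}$ and an irrationally indifferent fixed point $\alpha\in\widehat F_S$ of $g$.

\begin{lemma}\label{swap_lem}
We have $S'\neq S$. If $\beta$ is parabolic, its immediate basins are disjoint from $S\cup S'$.
\end{lemma}

\begin{proof}
At a fixed point of $p$, the multiplier of $g$ is real and non-negative. So $\alpha'=p(\alpha)\in\widehat F_{S'}$ is a second irrationally indifferent fixed point of $g$. By (P3), a pair of $g$-fixed rays separates $\alpha\in S$ from $\alpha'\in S'$. By Lemma~\ref{F_lem}(2) this pair is not a cut, so it lands at $\beta$. Hence $S\neq S'$. In the same way, a ray pair separating $\alpha$ or $\alpha'$ from an immediate basin of $\beta$ must land at $\beta$.
\end{proof}

Let $Y$ be the component containing $\beta$ of the set of $z\in\cK$ with $p^n(z)\in\overline S$ for even $n$ and $p^n(z)\in\overline{S'}$ for odd $n$. Define $Y'$ by exchanging $S$ and $S'$. These are full continua, $\widehat F_S\subset Y$, and $Y\cap Y'=\{\beta\}$. The component of $p^{-1}(Y')$ containing $\beta$ meets $\cS$ only at $\beta$, and lies in $\overline S$ near $\beta$. So it lies in $\overline S$ and equals $Y$. Likewise $Y'$ is a component of $p^{-1}(Y)$. Set $Q_\beta=Y\cup Y'$.

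\begin{lemma}\label{two_lem}
The set $Q_\beta$ contains a critical point of $p$. If $\beta$ is repelling, it contains at least two, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $\cK$. The components of $g^{-n}(\{G<1\}\setminus\cS)$ are the \emph{pieces of depth $n$}; they are Jordan domains. Let $T_n^\alpha$ be the one containing $\alpha$. The map $g:T^\alpha_{n+1}\to T_n^\alpha$ is proper and $T^\alpha_{n+1}\subsetneq T^\alpha_n$. Since $|g'(\alpha)|=1$, the Schwarz lemma shows that it has a critical point. Thus the continuum $\bigcap_n\overline{T^\alpha_n}\subset Y$ contains a critical point of $g$. This proves the first claim.

Suppose that $\beta$ is repelling and that $Q_\beta$ contains only one critical point of $p$, a simple one. Then $g:Y\to Y$ has degree two. An immediate basin of an attracting or parabolic periodic point $y\in Y$ misses $\cS$, as do its images. So it visits the same sectors as $y$, and lies in $Y$. By (P4), $Y$ is the filled Julia set of a quadratic-like restriction $q:U'\to U$ of $g$. By Lemma~\ref{quad_lem}, $P_q$ contains no iterated preimage of $\beta$. We will deduce that $F_S=\{\beta\}$, a contradiction.

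Let $T_n\subset S$ be the piece of depth $n$ with $\beta$ on its boundary. Then $g(T_{n+1})=T_n$ and $\bigcap_n\overline{T_n}\subset Y$. A point of $Y\cap\partial T_n$ is mapped by $g^n$ to $\beta$, so it is not critical for $g^n$. Near such a point, $g^n$ maps $\overline{T_n}$ homeomorphically to $\overline S$, and maps $Y$ into $\overline S$. Hence $Y\cap\overline{T_n}$ is open and closed in $Y$. It follows that $Y\subset\overline{T_n}$ and $P_q\cup\{\alpha\}\subset T_n$ for all $n$.

Fix $m$ with $\overline{T_m}\subset U'$. Let $\mathcal A$ consist of the closures of the pieces of depth $m+1$ in $T_m$ other than $T_{m+1}$, and the closures of the pullbacks of $X_r$ in $T_m$ of order at most $2m+1$. For small $r$, this is a finite family of closed Jordan disks in $U\setminus P_q$. Each has a simply connected neighborhood in $U\setminus P_q$ that meets $\Omega$.

Let $W\subset S$ be a pullback of $X_r$ of order $k$. It lies in a piece of depth $n$ whenever $2n\leq k$. Let $n$ be maximal with $2n\leq k$ and $W\subset T_n$. Then $n\to\infty$ as $\dist(W,\beta)\to0$. We claim that, for $n\geq m$, the set $q^{n-m}(W)$ lies in a member of $\mathcal A$. This is clear if $k\leq 2n+1$. Otherwise $W$ lies in a piece $T\subset T_n$ of depth $n+1$ with $T\neq T_{n+1}$. Such a piece misses $Y=q^{-1}(Y)$, so $q^{n-m}(T)\neq T_{m+1}$, and the claim follows. By the shrinking principle, $\diam W\to0$ as $\dist(W,\beta)\to0$. Thus $F_S=\{\beta\}$.
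\end{proof}

\begin{proposition}\label{count_prop}
At least two of the $d+1$ fixed rays of an anti-polynomial with connected Julia set land at tame points.
\end{proposition}

\begin{proof}
To each non-tame landing point $\beta$, assign the critical points of $p$ that lie in $Q_\beta$ or in an immediate parabolic basin of $\beta$. If $\beta$ is parabolic, its immediate basins contain a critical point, and this point is not in $Q_\beta$ by Lemma~\ref{swap_lem}. So by Lemma~\ref{two_lem}, at least two critical points (with multiplicity) are assigned to $\beta$ in every case.

No critical point is assigned twice. Indeed, let $\tilde\beta\neq\beta$ be another non-tame landing point. As $p$ exchanges the two halves of $Q_{\tilde\beta}$, the only fixed point of $p$ in it is $\tilde\beta$. Hence the invariant continuum $Q_{\tilde\beta}$ misses $\beta$. It therefore misses the basins of $\beta$ and lies in a single sector at $\beta$. If $z\in Q_\beta\cap Q_{\tilde\beta}$, then $z$ and $p(z)$ would be points of $Q_{\tilde\beta}$ in different sectors at $\beta$. So $Q_\beta\cap Q_{\tilde\beta}=\emptyset$.

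Thus there are at most $(d-1)/2$ non-tame landing points. Since $p$ reverses the cyclic order of the rays landing at a fixed point, it fixes at most two of them. So at most $d-1$ fixed rays land at non-tame points.
\end{proof}

\begin{remark}
For $d=2$ the first assertion of Lemma~\ref{two_lem} is enough to find a tame point, because the three fixed rays land at two or more points. So (P5) is not needed in that case.
\end{remark}

\section{Nice neighborhoods and area estimates}\label{nice_sec}

From now on $p$ is holomorphic or antiholomorphic and $\beta$ is tame. The radius $r_0$ in Definition~\ref{tame_def} can be taken as small as we wish. We put $D=2^{d-1}$.

\subsection{Nice neighborhoods}

\begin{lemma}\label{nice_lem}
There are open sets $V_r$, $0<r\leq r_*$, increasing with $r$, with the following properties.
\begin{enumerate}
\item $X_r\subset V_r\subset X_{r_0}$. Each component of $V_r$ is simply connected, contains one point of $X$, and shrinks to it as $r\to0$. If $\beta$ is repelling, then $V_r\subset X_{Mr}$ for a constant $M$.
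\item If a pullback $W$ of $V_s$ meets a pullback $W'$ of $V_r$ of smaller order, then $\overline W\subset W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p$ maps $X$ to $\beta$, tameness shows that a pullback $W$ of $X_{r_0}$ of positive order has $\diam W\to0$ as $\dist(W,X)\to0$. If $\beta$ is repelling, then moreover $\diam W\leq C\dist(W,X)$ for $W$ close to $X$. To see this, fix $\delta$ so that pullbacks meeting $B(\beta,\delta)$ lie in a small linearizing disk, and iterate $p(W)$ until it ceases to meet $B(\beta,\delta)$. This shows that $|z-\beta|$ varies by a bounded factor over $p(W)$. Hence $\dist(z,X)$ varies by a bounded factor over $W$.

Choose $\rho<r_0$ such that pullbacks of $X_{r_0}$ of positive order that meet $X_\rho$ lie in $X_{r_0}$. Let $O_n=\bigcup_{k=0}^np^{-k}(X_\rho)$. We claim that each component of $O_n$ lies in a pullback of $X_{r_0}$. If this holds for $n$, then each component of $p^{-1}(O_n)$ lies in a pullback of positive order. A component of $O_{n+1}=X_\rho\cup p^{-1}(O_n)$ is either one of these, or a union of parts of $X_\rho$ and of such components meeting $X_\rho$. In the latter case it lies in $X_{r_0}$. This proves the claim.

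Consequently, any two points in a component of $O=\bigcup_{k\geq1}p^{-k}(X_\rho)$ lie in a common pullback of $X_{r_0}$ of positive order. Form the union of $X_r$ and all components of $O$ that meet it, and fill in the holes of each component. Call the result $V_r$. By the first paragraph, (1) holds and $\overline{V_r}\subset X_\rho$ when $r$ is small. Also $\partial V_r\cap O=\emptyset$. In (2), let $k'$ be the order of $W'$. Then $p^{k'}(\overline W)$ is a connected subset of $O$ that meets $V_r$. So it lies in $V_r$, and $\overline W\subset W'$.
\end{proof}

Set
$$
E_r=\bigcup_{k\geq0}p^{-k}(V_r),\qquad E_r'=\bigcup_{k\geq1}p^{-k}(V_r).
$$
By Lemma~\ref{nice_lem}(2), the components of these sets are pullbacks of $V_r$. Each component of $E_r$ is a component of $V_r$ or of $E'_r$. \emph{All of them have degree at most $D$.} Indeed, if $W$ is a component of $E_r'$ of order $k$, then $W,\dots,p^{k-1}(W)$ are distinct components of $E_r'$. So each critical point lies in at most one of them, and the Riemann--Hurwitz formula gives the bound.

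We record the standard distortion estimates for maps of bounded degree.

\begin{lemma}\label{dist_lem}
Let $\phi:U\to U'$ be a proper (anti)holomorphic map of degree at most $n$ between bounded simply connected domains.
\begin{enumerate}
\item The preimage of a set of hyperbolic diameter $t$ is covered by $n$ hyperbolic disks of a radius that depends only on $n$ and $t$, and tends to $0$ with $t$.
\item Let $Z_0\Subset U'$ be a domain, $P$ a component of $\phi^{-1}(Z_0)$, and $A\subset Z_0$ measurable. Then
$$
c\,|A|(\diam P)^2\leq|P\cap\phi^{-1}(A)|\leq\omega(|A|)\,|P|,
$$
where $c>0$ and the increasing function $\omega$ depend only on $n,Z_0,U'$, and $\omega(t)\to0$ as $t\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
After uniformization, $\phi$ is a Blaschke product. If $|\phi(z)|\leq\tau$, then one of its factors has modulus at most $\tau^{1/n}$ at $z$. This gives (1). For (2), normalize so that $0\in P$, $\phi(0)=0$, and $0$ corresponds to a fixed base point of $Z_0$. By (1), $P$ lies in a fixed compact subdisk. Such Blaschke products form a precompact family with non-constant limits. So on this subdisk $|\phi'|$ is uniformly bounded, and the area of $\{|\phi'|<\epsilon\}$ tends uniformly to $0$ with $\epsilon$. The change of variables formula and the Koebe theorem now give both inequalities.
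\end{proof}

\subsection{Cells}

Let $V=V_{r_*}$, and fix $r_1$ with $\overline{V_{r_1}}\subset V$. For each critical point $c\in E'_{r_*}$, let $v_c$ be the first of the points $p(c),p^2(c),\dots$ that lies in $V$. Let $Z$ be the union of $V_{r_1}$ and those components of $E'_{r_*}$ that contain some $v_c$. It has finitely many components, each of which meets $\Omega$. By Lemma~\ref{nice_lem}(2), $\overline Z\subset V$, and a connected subset of $E'_{r_*}$ that meets $Z$ lies in $Z$.

A \emph{cell} is a pullback $P$ of $Z$ such that the pullback $P^*\supset P$ of $V$ of the same order has degree at most $D^2$. Lemma~\ref{dist_lem} applies to all cells with uniform constants. Each cell is a pullback of $V_{r_1}$ or of $V$. So two cells are nested or disjoint, and a cell lies in only finitely many others.

\begin{lemma}\label{cell_lem}
Let $s\leq r\leq r_1$, and let $U$ be a pullback of $V_r$ of order $k$ and degree at most $D$. Each component $W$ of $U\cap p^{-k}(E_s')$ lies in a cell $P$ with $P^*\subset U$, whose order $j$ satisfies $p^j(P\cap p^{-k}(E_s'))\subset E_s$.
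\end{lemma}

\begin{proof}
Pick $z\in W$, and let $j>k$ be minimal with $p^j(z)\in Z$. Let $P$ and $P^*$ be the pullbacks of $Z$ and $V$ of order $j$ containing $z$, and put $P_i^*=p^i(P^*)$. Then $P^*\subset U$. For $k<i<j$, the set $P^*_i\subset E'_{r_*}$ contains the point $p^i(z)\notin Z$, so it is disjoint from $Z$.

Suppose that a critical point $c$ lies in $P^*_i$ and $P^*_{i'}$, where $k\leq i<i'<j$. Then $v_c=p^t(c)$ with $1\leq t\leq j-i'$. So $v_c\in P^*_{i+t}$ with $k<i+t<j$. Thus $v_c\in E'_{r_*}$, whence $v_c\in Z$, a contradiction. Therefore $P^*_k$ has degree at most $D$, and $P$ is a cell.

The last inclusion in the statement holds because $P^*_i$ misses $V_s$ for $k<i<j$. Finally, $W$ is a pullback of $V_s$ of order at least $j$. So $p^j(W)$ is a component of $V_s$ or a connected subset of $E'_{r_*}$. It meets $Z$, hence lies in $Z$, and $W\subset P$.
\end{proof}

\begin{lemma}\label{small_lem}
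\begin{enumerate}
\item Given $r\leq r_1$ and $\epsilon>0$, for all small $s$ every component $W$ of $E_s$ satisfies $\diam W\leq\epsilon\dist(W,\C\setminus E_r)$. In particular, the maximal diameter of such components tends to $0$ with $s$.
\item If the orbit of $z$ accumulates on $X$, then $z$ lies in cells $P$ with $\diam P^*$ arbitrarily small.
\item $|E_r|\to0$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $s<r$ so that the components of $V_s$ have hyperbolic diameter at most $1$ in $V_r$. Let $W$ be a component of $E_s$, and let $U\supset W$ be the component of $E_r$, of order $k$. Either $p^k(W)\subset V_s$, or $W$ lies in a cell $P$ with $P^*\subset U$, by Lemma~\ref{cell_lem}. In both cases Lemma~\ref{dist_lem}(1) bounds the hyperbolic diameter of $W$ in $U$ by a constant independent of $r$. So the inclusion $W\to U$ contracts hyperbolic metrics by a definite factor. Repeating this step, we make the hyperbolic diameters of the components of $E_s$ in $E_r$ as small as we wish. The Koebe theorem gives the claim.

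(2) Apply Lemma~\ref{cell_lem} with $s=r$ to the component of $E_r$ containing $z$, and use (1).

(3) Apart from countably many points, $\bigcap_rE_r$ consists of points $z\in\cK$ as in (2). By Lemma~\ref{dist_lem}(2), every cell satisfies $|P\cap\Omega|\geq c'(\diam P)^2$. So no such $z$ is a density point of $\cK$, and $\bigcap_rE_r$ has zero area.
\end{proof}

If $U$ is a pullback of $V_r$ of order $k$, we call the components of $U\cap p^{-k}(E_r')$ its \emph{children}. They are pullbacks of $V_r$ of larger order.

\begin{proposition}\label{sparse_prop}
Let $\eta>0$. For all small $r$ and every pullback $U$ of $V_r$ of degree at most $D$, the children of $U$ have total area at most $\eta|U|$, and each child $W$ satisfies $\diam W\leq\eta\dist(W,\partial U)$.
\end{proposition}

\begin{proof}
Cover the children by the cells of Lemma~\ref{cell_lem}, with $s=r$, and keep only the maximal ones. These are disjoint subsets of $U$. By Lemma~\ref{dist_lem}(2), the children occupy a proportion at most $\omega(|E_r|)$ of each. If a child $W$ lies in such a cell $P$ of order $j$, then $p^j(W)$ is a connected subset of $Z\cap E_r$. By Lemmas~\ref{small_lem}(1) and~\ref{dist_lem}(1), the hyperbolic diameter of $W$ in $P^*\subset U$ is uniformly small. Together with Lemma~\ref{small_lem}(3), this proves both claims.
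\end{proof}

\begin{corollary}\label{area_cor}
If $\beta$ is repelling, then $|E_r|=O(r^a)$ for some $a>0$.
\end{corollary}

\begin{proof}
We have $V_{r/L}\subset X_{Mr/L}$ and $X_r\subset V_r$. By Lemma~\ref{dist_lem}(1), we can fix $L$ so large that $|U\cap p^{-k}(V_{r/L})|\leq|U|/4$ for each component $U$ of $E_r$, where $k$ is its order. The rest of $U\cap E_{r/L}$ lies in the children of $U$. Hence $|E_{r/L}|\leq|E_r|/2$ for all small $r$.
\end{proof}

\subsection{Flattening functions}

\begin{proposition}\label{flat_prop}
For each small $r$ there is $s\in(0,r)$ with the following property. For every Lipschitz function $u:\C\to\mathbb R$ there is a continuous $\tilde u\in W^{1,2}_{\rm loc}(\C)$ that equals $u$ off $E_r$ and is locally constant on $E_s$. Moreover, each component $U$ of $E_r$ satisfies
$$
\int_U|\nabla\tilde u|^2\leq C\,\|\nabla u\|^2_{L^\infty(U)}|U|,
$$
where $C$ depends only on $d$. If $u$ is constant on $U$, then $\tilde u=u$ on $U$.
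\end{proposition}

\begin{proof}
Choose $s$ so that the components of $V_s$ have hyperbolic diameter at most $1$ in $V_r$. Let $U$ be a pullback of $V_r$ of order $k$ and degree at most $D$. Define $A_U$ as the union of $U\cap p^{-k}(V_s)$ and the children of $U$ that contain a critical point of $p^k$. By Lemma~\ref{dist_lem} and Proposition~\ref{sparse_prop}, $A_U$ is covered by $2D$ hyperbolic disks in $U$ whose radius depends only on $d$. Each child lies in $A_U$ or is disjoint from it. In the second case $p^k$ maps it univalently onto a component of $E_r'$, so it again has degree at most $D$.

We first describe a single step. Let $v$ be Lipschitz, and let $\chi=\max(0,1-\dist_U(\cdot,A_U))$, using hyperbolic distance. The components $O$ of $\{\chi>0\}$ have bounded hyperbolic diameter. Pick $z_O\in O$ and replace $v$ on $O$ by $(1-\chi)v+\chi\, v(z_O)$. The new function is locally constant on $A_U$. It differs from $v$ only on a relatively compact subset of $U$, and by at most the oscillation of $v$ on $U$. By the Koebe theorem, $|\nabla\chi|\,|v-v(z_O)|$ is bounded on $O$ by a constant times $\|\nabla v\|_{L^\infty(U)}$. So the step multiplies this norm by at most $C_0=C_0(d)\geq1$.

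Take $r$ so small that Proposition~\ref{sparse_prop} holds with $\eta=1/(2C_0^2)$. Let $\cG_0$ be the set of components of $E_r$. Let $\cG_{m+1}$ be the set of those children of the domains $U\in\cG_m$ that are disjoint from $A_U$. Put $u_0=u$, and obtain $u_{m+1}$ from $u_m$ by performing the step in every $U\in\cG_m$.

The Lipschitz constant of $u_m$ is $O(C_0^m)$, and the members of $\cG_m$ have diameter $O(\eta^m)$. So $u_m$ converges uniformly to a function $\tilde u$. Inside $U\in\cG_0$, the members of $\cG_m$ have total area at most $\eta^m|U|$. Hence, for all $n$,
$$
\int_U|\nabla u_n|^2\leq\sum_{m\geq0}C_0^{2m+2}\eta^m\,\|\nabla u\|_{L^\infty(U)}^2|U|=2C_0^2\,\|\nabla u\|_{L^\infty(U)}^2|U| .
$$
This bound passes to the weak limit.

Finally, let $p^j(z)\in V_s$, and suppose that $z\in U\in\cG_m$, where $U$ has order $k\leq j$. Then $z\in A_U$, or else $z$ lies in a member of $\cG_{m+1}$ with order in $(k,j]$. Starting with $m=0$, we find $U$ with $z\in A_U$. Later steps do not change the function on $A_U$, so $\tilde u$ is locally constant on $E_s$.
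\end{proof}

\section{The surgery}\label{surgery_sec}

\subsection{An invariant complex structure}

The following model is constructed in Appendix~\ref{model_app}.

\begin{lemma}\label{model_lem}
There are a locally quasiconformal homeomorphism $H:\D\to\D$ and a set $\Sigma\subset\D$ with the following properties.
\begin{enumerate}
\item $H$ and $\Sigma$ are real-symmetric, and $H$ is increasing on $(-1,1)$.
\item $\Sigma\cup\{1\}$ is compact, $0\in\Int\Sigma$, and $\Sigma$ is forward invariant under $z^d$. Near $1$ it coincides with the sector $\{e^{-x+iy}:x>0,\ |y|\leq x\}$.
\item $H(z^d)=b_d(H(z))$, and hence $H(\overline z^d)=B_d(H(z))$, for $z\notin\Sigma$.
\item On $\Sigma$, the dilatation of $H$ is $O(\log(4/|1-z|))$.
\end{enumerate}
\end{lemma}

Let $\kappa:\D\to\Omega$ be the conformal map that conjugates $z^d$ or $\overline z^d$ to $p$ and takes $(0,1)$ to our fixed ray. By Lindel\"of's theorem, $\Sigma_p=\kappa(\Sigma)\cup\{\beta\}$ is compact. It is forward invariant and meets $\cK$ only at $\beta$. We take $r_0$ so small that $X_{r_0}$ misses $\Sigma_p$. Then so do all the sets $E_r$.

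Let $\mu$ be the Beltrami coefficient of $H\circ\kappa^{-1}$ on $\Omega$, extended by $0$ on $\cK$, and let $\Lambda=(1+|\mu|)/(1-|\mu|)$. By Lemma~\ref{model_lem}(3), $p$ preserves this complex structure at points outside $\Sigma_p$. In particular, $\Lambda\circ p=\Lambda$ there.

\begin{lemma}\label{dil_lem}
\begin{enumerate}
\item For each small $s$, the function $\Lambda$ is essentially bounded off $E_s\cup(\Sigma_p\cap B(\beta,s))$. If $\beta$ is repelling, the bound is $O(\log(1/s))$.
\item $\int_{\Sigma_p\cap B(\beta,t)}\Lambda=O(t^2\log(1/t))$ as $t\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $\beta$, the set $\Sigma_p\setminus\{\beta\}$ is the union of the compact sets
$$
\Pi_n=\kappa\bigl(\{e^{-x+iy}:|y|\leq x,\ d^{-n-1}\leq x\leq d^{-n}\}\bigr).
$$
We have $p(\Pi_{n+1})=\Pi_n$, $\Pi_n\to\beta$, and $\Lambda=O(n)$ on $\Pi_n$.

If $\beta$ is repelling, then $\Pi_n$ converges geometrically. So $\Lambda(z)=O(\log(1/|z-\beta|))$ on $\Sigma_p$ near $\beta$, which gives (2). If $\beta$ is parabolic with $\nu$ petals, then $\Pi_n$ lies in a repelling petal for large $n$. The asymptotics of the Fatou coordinate \cite[\S10]{Mil} give $|z-\beta|\asymp n^{-1/\nu}$ on $\Pi_n$ and $\diam\Pi_n=O(n^{-1-1/\nu})$. So the integral in (2) is at most $C\sum_{n\geq ct^{-\nu}}n^{-1-2/\nu}=O(t^2)$.

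These estimates also prove (1) on $\Sigma_p$. Let $z\in\Omega\setminus(\Sigma_p\cup E_s)$, and let $w$ be the last point of its orbit outside $\Sigma_p$. Then $\Lambda(z)=\Lambda(p(w))$ and $w\notin X_s$. Since $p$ is injective near $\beta$ and $p(\Pi_{n+1})=\Pi_n$, there is $c>0$ with $p^{-1}(\Sigma_p)\cap B(\beta,c)\subset\Sigma_p$. Thus $|w-\beta|\geq c$. As $p$ is monic, $|p(w)-\beta|\geq\min(s,c)^d$, and (1) follows.
\end{proof}

\subsection{Test functions}

A \emph{test function} is a continuous function $u\in W^{1,2}(\Ch)$. Its \emph{energy} is $I(u)=\int\Lambda|\nabla u|^2$. A \emph{bump} at $z$ is a test function that equals $1$ near $z$.

\begin{lemma}\label{test_lem}
\begin{enumerate}
\item For disjoint compact sets $A,B\subset\Ch$, there is a test function of finite energy that equals $1$ on $A$ and $0$ on $B$.
\item Every $z\in\Ch$ has bumps with arbitrarily small support and arbitrarily small energy.
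\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a smooth function $u$ that equals $1$ near $A$, equals $0$ near $B$, and is constant near $\beta$. Apply Proposition~\ref{flat_prop}, with $r$ so small that $u$ is constant on each component of $E_r$ meeting $A\cup B$. Then $\tilde u=u$ on $A\cup B\cup\Sigma_p$. Also $\nabla\tilde u$ vanishes almost everywhere on $E_s$ and on the part of $\Sigma_p$ near $\beta$. By Lemma~\ref{dil_lem}(1), $I(\tilde u)<\infty$.

(2) It suffices to find bumps $u_j$ whose supports shrink to $z$, with $u_j=1$ on the support of $u_{j+1}$ and $\sum_j1/I(u_j)=\infty$. Indeed, their gradients are carried by disjoint sets. So the convex combination of $u_m,\dots,u_n$ with weights proportional to $1/I(u_j)$ has energy $(\sum_{j=m}^n1/I(u_j))^{-1}$. In particular, bumps with shrinking supports and bounded energy suffice. This settles the case $z\in\Omega$, where $\Lambda$ is locally bounded. For $z\in\cK$ there are three cases.

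\emph{Case 1: $z\notin E_{r'}$ for some $r'\leq r_1$.} This includes $z=\beta$. By Lemma~\ref{small_lem}(1), fix a small $r$ such that every component $U$ of $E_r$ satisfies $\diam U\leq\dist(U,z)/100$. Let $u_t$ be the radial function that equals $1$ on $B(z,t)$, equals $0$ off $B(z,2t)$, and has slope $1/t$ in between. The components of $E_r$ on which $u_t$ is not constant lie in $B(z,3t)\setminus B(z,t/2)$. So the function $\tilde u_t$ of Proposition~\ref{flat_prop} equals $1$ on $B(z,t/2)$, vanishes off $B(z,3t)$, and has Dirichlet integral bounded independently of $t$. It is locally constant on $E_s$ and equals $u_t$ on $\Sigma_p$. By Lemma~\ref{dil_lem},
$$
I(\tilde u_t)\leq C+t^{-2}\int_{\Sigma_p\cap B(z,3t)}\Lambda=O(\log(1/t)).
$$
(For $z\neq\beta$ the integral vanishes when $t$ is small.) Take $t=7^{-j}$ and use the divergence of the harmonic series.

\emph{Case 2: the orbit of $z$ hits $X$.} Let $k$ be minimal with $p^k(z)=\beta$. Then $\Lambda\circ p^k=\Lambda$ near $z$. Pulling back a bump at $\beta$ of small support to a neighborhood of $z$ multiplies its energy by the local degree of $p^k$.

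\emph{Case 3: the orbit of $z$ accumulates on $X$.} By (1), fix a test function $u$ of finite energy that equals $1$ on $\overline Z$ and has compact support in $V$. Let $P\ni z$ be a cell of order $j$. The sets $P^*,\dots,p^j(P^*)$ miss $\Sigma_p$, so $\Lambda\circ p^j=\Lambda$ on $P^*$. Hence $u\circ p^j\vert_{P^*}$, extended by zero, is a bump at $z$ of energy at most $D^2I(u)$. By Lemma~\ref{small_lem}(2), its support can be made arbitrarily small.
\end{proof}

\subsection{Integration of the complex structure}

Let $\mu_n$ equal $\mu$ where $\Lambda\leq n$, and $0$ elsewhere. Let $h_n$ be the quasiconformal homeomorphism with Beltrami coefficient $\mu_n$ that fixes $\infty$ and two other chosen points of $\Omega$.

\begin{proposition}\label{conv_prop}
A subsequence of $(h_n)$ converges uniformly to a homeomorphism $h$ of $\Ch$. The map $h$ is conformal on $\Int\cK$, and $h\circ\kappa\circ H^{-1}$ is conformal on $\D$.
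\end{proposition}

\begin{proof}
We use the spherical metric. By the Loewner property of the sphere \cite[Chapters~7--8]{Hei}, there is a positive decreasing function $\Psi$, with $\Psi(t)\to\infty$ as $t\to0$, such that a test function equal to $1$ and $0$ on disjoint non-degenerate continua $A$ and $B$ has Dirichlet integral at least $\Psi(\dist(A,B)/\min(\diam A,\diam B))$. The Dirichlet integral of $u\circ h_n^{-1}$ is at most $I(u)$. So if $u=1$ on $A$ and $u=0$ on $B$, then for all $n$
\begin{equation}\label{loewner}
\Psi\left(\frac{\dist(h_n(A),h_n(B))}{\min(\diam h_n(A),\diam h_n(B))}\right)\leq I(u).
\end{equation}

Given $z$, let $B$ be the complement of a small disk around $z$. It contains two of the three normalizing points, so $\diam h_n(B)$ is bounded below. Take a bump at $z$ of small energy that vanishes on $B$, and a closed disk $A$ around $z$ on which it equals $1$. By \eqref{loewner}, $\diam h_n(A)$ is small, uniformly in $n$. Thus $(h_n)$ is equicontinuous, and a subsequence converges uniformly to a continuous surjection $h$.

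On each compact subset of $\D$, the maps $h_n\circ\kappa\circ H^{-1}$ are conformal for large $n$. Their limit is non-constant by the normalization, so it is conformal. In particular, $h$ is injective on $\Omega$.

Suppose that $h(z)=h(z')$ with $z\neq z'$. Choose disjoint continua $A\ni z$ and $B\ni z'$, each containing a disk in $\Omega$. Then $\diam h_n(A)$ and $\diam h_n(B)$ are bounded below along the subsequence, while $\dist(h_n(A),h_n(B))\to0$. This contradicts \eqref{loewner} for the function given by Lemma~\ref{test_lem}(1). So $h$ is a homeomorphism. It is conformal on $\Int\cK$ because each $h_n$ is.
\end{proof}

\section{Proofs of the main theorems}\label{main_sec}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We treat the antiholomorphic case; the holomorphic one is the same with $b_d$ in place of $B_d$. Let $h$ be given by Proposition~\ref{conv_prop}, and put $\phi=h\circ\kappa\circ H^{-1}$. Define
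$$
R=\phi\circ B_d\circ\phi^{-1}\ \text{ on }h(\Omega),\qquad R=h\circ p\circ h^{-1}\ \text{ on }h(\Ch\setminus\Sigma_p).
$$
The two formulas agree on the overlap by Lemma~\ref{model_lem}(3). The first is antiholomorphic. The truncations $\mu_n$ are $p$-invariant off $\Sigma_p$, so $h_n\circ p\circ h_n^{-1}$ is antiholomorphic off $h_n(\Sigma_p)$. Passing to the limit, the second formula is antiholomorphic too. Thus $R$ is anti-meromorphic on $\Ch\setminus\{h(\beta)\}$, and it is at most $d$-to-$1$. So it extends to an anti-rational map of degree $d$. By continuity along $h(\cK)$, it fixes $h(\beta)$.

The domain $h(\Omega)$ is completely invariant and lies in the Fatou set of $R$. Repelling periodic points of $p$ other than $\beta$ are dense in $\cJ$, and $h$ is a local conjugacy along their orbits. So $h(\cJ)$ lies in the Julia set of $R$, and $h(\Omega)$ is a Fatou component. On it $R$ is conjugate to $B_d\vert_\D$, so it is a parabolic basin. The orbit $B_d^n(0)$ tends to $1$ along the real axis. Hence its $\phi$-image tends to $h(\beta)$, which is therefore the parabolic point. After a M\"obius change of coordinate sending $h(\beta)$ to $\infty$, we have $R\in\cF_d$ and $\cK(R)=h(\cK)$.

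Now let $\beta$ be repelling, and return to the normalization $h(\infty)=\infty$. By Lemma~\ref{dil_lem}(1), $\Lambda\leq C\log(1/s)$ almost everywhere off $E_s\cup B(\beta,s)$. By Corollary~\ref{area_cor}, $|\{\Lambda>n\}|$ decays exponentially in $n$. The Jacobian $J_n$ of $h_n$ satisfies $|Dh_n|^2\leq\Lambda J_n$. So on any bounded disk,
$$
\int|Dh_n|^{3/2}\leq\Bigl(\int\Lambda^3\Bigr)^{1/4}\Bigl(\int J_n\Bigr)^{3/4}=O(1).
$$
Hence $h_n\to h$ weakly in $W^{1,3/2}_{\rm loc}(\C)$ along the subsequence. Since $\mu_n\to\mu$ boundedly and almost everywhere, $\overline\partial h=\mu\,\partial h$. Near $\infty$ the map $h$ is quasiconformal. Thus $h$ is a David map, and $\overline\partial h=0$ almost everywhere on $\cK$.
\end{proof}

To pass to correspondences, we use the realization theorems for parabolic maps.

\begin{theorem}[{\cite[Theorem~A]{LMM}, \cite[Main Theorem]{BLLM}}]\label{real_thm}
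For each $R\in\cF_d$ there is a polynomial $f$ of degree $d+1$, univalent on $\overline\D$ and with a unique critical point on $\mathbb S^1$, such that \eqref{corr} is a mating of $R$ and $\pmb\Gamma_d$. For each $R\in\cF_d^+$ there is a $d$:$d$ holomorphic correspondence that is a mating of $R$ and $\mathcal H_{d+1}$. Here matings are defined as in the introduction, with $\cK(R)$ in place of $\cK(p)$, and the conjugacy can be taken to be a quasiconformal map $\Phi$ of $\Ch$ with $\overline\partial\Phi=0$ almost everywhere on $\cK(R)$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
By Proposition~\ref{count_prop} in the first case, and by Corollary~\ref{tame_cor} in the second, some fixed ray of $p$ lands at a tame point $\beta$. Let $R$ and $h$ be given by Theorem~\ref{thmC}, and apply Theorem~\ref{real_thm} to $R$. The homeomorphism $\Phi\circ h$ is conformal on $\Int\cK(p)$ and conjugates $p\vert_{\cK(p)}$ to the $d$-to-$1$ branch of the resulting correspondence. So this correspondence is a mating of $p$ and the group.

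Under the additional hypothesis of either theorem, $\beta$ is repelling, and $h$ is a David map. Post-composition with a quasiconformal map preserves this class \cite[Proposition~2.5]{LMMN}. David maps and their inverses preserve null sets \cite[Chapter~20]{AIM}, so $\overline\partial(\Phi\circ h)=0$ almost everywhere on $\cK(p)$. Hence the mating is a David mating.
\end{proof}

\appendix

\section{The model map}\label{model_app}

\begin{proof}[Proof of Lemma~\ref{model_lem}]
Write $m(z)=z^d$ and $b=b_d$. The only critical point of $b$ in $\D$ is $0$; let $a=b(0)$. In the coordinate $\zeta=(1-z)/(1+z)$, the map $b$ is the odd germ
$$
\zeta\mapsto d^{-1}\tanh(d\operatorname{artanh}\zeta)=\zeta-\tfrac13(d^2-1)\zeta^3+\cdots.
$$
So in a coordinate $\xi=\mathrm{const}/\zeta^2$ it becomes a simple parabolic germ $\xi\mapsto\xi+1+O(1/\xi)$. All constructions below are made real-symmetrically. We use the fact that an orientation-preserving, piecewise smooth, bi-Lipschitz homeomorphism between the boundaries of two curvilinear polygons without cusps extends quasiconformally.

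\emph{Step 1: two forward invariant sets.} Normalize the attracting Fatou coordinate of $b\vert_\D$ to vanish at $0$, so that it equals $1$ at $a$. Its inverse $\psi$ is defined on a right half-plane and satisfies $\psi(w+1)=b(\psi(w))$. Since $\psi$ takes the critical value $a$ only at $w=1$, repeated lifting extends it to a univalent map $\C\setminus(-\infty,0]\to\D$. Put
$$
\Xi=\{\re w\geq1/2\}\cup\{|\im w|\geq\ell\}.
$$
If $\ell$ is large, then $\psi(w)\to1$ as $w\to\infty$ in $\Xi$. On a wide sector around the positive axis, this is the usual asymptotic behavior of the Fatou coordinate. The remaining values of $\psi$ are backward iterates of points where the attracting and repelling petals overlap \cite[\S10]{Mil}. Define
$$
\Sigma_0=\{0\}\cup\{e^{-x+iy}:x>0,\ |y|\leq\pi,\ x\geq\min(|y|,1)\},\qquad \Sigma_0'=\psi(\Xi),
$$
and $\Sigma_n=m^{-n}(\Sigma_0)$, $\Sigma_n'=b^{-n}(\Sigma_0')$. The sets $\Sigma_0$ and $\Sigma_0'$ are forward invariant and contain the respective critical values in their interiors. So both sequences increase, their closures are closed Jordan disks, and their interiors exhaust $\D$. In $\D$, the common boundary of $\Sigma_0$ and $\Sigma_1$ is $\{x=|y|\leq1/d\}$. That of $\Sigma_0'$ and $\Sigma_1'$ is $\psi(\{|\im w|=\ell,\ \re w\leq-1/2\})$.

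\emph{Step 2: the map on $\Sigma_0$.} For $x\leq1/d$ put $t=-\log_dx\geq1$. Consider the curve in $\Xi$ consisting of the lower semicircle of radius $t$ about $1/2-i\ell$, the segment $\{\re w=1/2+t,\ |\im w|\leq\ell\}$, and the upper semicircle of radius $t$ about $1/2+i\ell$. Map the cross-section $-1\leq y/x\leq1$ onto this curve, with each third of the interval running through one part at constant speed. The resulting map has dilatation $O(t)$.

On the two sides $x=\pm y\leq1$ of $\Sigma_0$, prescribe the values $w=1/2+\log_dx\pm i\ell$. This agrees with the map just defined. Send the rest of $\partial\Sigma_0$ smoothly to the vertical side of $\Xi$. Extend quasiconformally over the compact polygon $\Sigma_0\cap\{x\geq1/d\}$, with $0\mapsto1$. Composing with $\psi$ gives $H:\Sigma_0\to\Sigma_0'$ with $H(0)=a$. We have $H\circ m=b\circ H$ on $\partial\Sigma_0\cap\partial\Sigma_1$, since replacing $x$ by $dx$ adds $1$ to $w$.

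\emph{Step 3: the map on $\Sigma_1$.} Let $H_1:\Sigma_1\to\Sigma_1'$ be the lift satisfying $b\circ H_1=H\circ m$ whose boundary extension fixes $1$. It agrees with $H$ on $\partial\Sigma_0\cap\partial\Sigma_1$. The set $\Sigma_1$ has a spike at each $d$-th root of unity. Remove short tips $\{x<x_0\}$ from the $d-1$ spikes that do not end at $1$, and call the remainder $\Sigma$. Put $H=H_1$ on these tips and on $\partial\Sigma_1$.

The closure of $\Sigma\setminus\Sigma_0$ is a compact polygon in $\D$ without cusps. The map $H$ is now defined on its boundary, and carries it to the boundary of the corresponding polygon in $\Sigma_1'$. Extend $H$ quasiconformally inside. We obtain a homeomorphism $H:\Sigma_1\to\Sigma_1'$.

\emph{Step 4: pulling back.} Suppose that $H:\Sigma_n\to\Sigma_n'$ is defined. Its lift $\Sigma_{n+1}\to\Sigma_{n+1}'$ fixing $1$ restricts to $H_1$ on $\Sigma_1$. So it agrees with $H$ on $\partial\Sigma_1$ and, inductively, on $\Sigma_n\setminus\Sigma_1$. Use it to define $H$ on $\Sigma_{n+1}\setminus\Sigma_n$. This yields a homeomorphism of $\D$. It is locally quasiconformal, because piecewise smooth curves are removable. The conjugacy relation holds outside $\Sigma_1$ and on the removed tips, that is, outside $\Sigma$. Finally, $m(\Sigma)\subset\Sigma_0\subset\Sigma$, and the dilatation bound comes from Step~2.
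\end{proof}

\end{document}
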